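# Discrete ergodic actions of mixed-identity-free groups are essentially free

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every discrete ergodic probability-measure-preserving action of a countable mixed-identity-free group is essentially free. This answers a question of Glasner (for free groups) and of Alekseev, Carderi, Thom and Tucker-Drob. We also prove Thom's conjecture that the full group of a hyperfinite equivalence relation has no discrete non-abelian free subgroup. As an application, a Cayley graph of Sym(n) or Alt(n) has polynomial diameter as soon as one nontrivial generator fixes a fixed positive proportion of the points.

## 1. Introduction

All actions preserve a probability measure. An action of a countable group Γ on a standard space (X, μ) is **discrete** if
$$\sup_{g\ne1}\mu(\operatorname{Fix}g)<1 .$$
Equivalently, Γ embeds as a discrete subgroup of the full group with the uniform metric.

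A group Γ is **mixed-identity-free** (MIF) if no nontrivial w ∈ Γ ∗ ℤ satisfies w(g) = 1 for all g ∈ Γ. Examples are non-abelian free groups and all acylindrically hyperbolic groups with trivial finite radical [HO].

Alekseev, Carderi, Thom and Tucker-Drob pose two problems [ACTT, Questions 1.4 and 1.5].

1. Is every discrete ergodic action of a countable MIF group essentially free? For free groups they attribute this question to Glasner.
2. Does the full group of a hyperfinite equivalence relation contain a discrete non-abelian free subgroup? Thom conjectured that it does not.

The best previous general result is that μ(Fix g) ≤ 1/2 for all g ≠ 1 in a discrete ergodic action of an MIF group [ACTT, Theorem 1.2]. Freeness was known for compact actions [ACTT, Theorem 1.3] and totally ergodic actions [TD]. Chakraborty [Ch] proved it for generalized Bernoulli actions, affine actions on compact abelian groups, and actions with atomic stabilizer distribution.

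We settle both problems.

**Theorem A.** *Let a countable MIF group Γ act on a standard probability space (X, μ). Then*
$$\sup_{g\neq1}\mu(\operatorname{Fix}g)=\mu\{v\in X:\operatorname{Stab}_\Gamma(v)\neq1\}.$$
*In particular, every discrete ergodic action of Γ is essentially free.*

By [AGV], an equivalent statement is that every invariant random subgroup H of Γ satisfies $\sup_{g\ne1}\mathbb P(g\in H)=\mathbb P(H\ne1)$.

**Theorem B.** *Every countable discrete MIF subgroup of the full group of a hyperfinite probability-measure-preserving equivalence relation is amenable. In particular, this full group has no discrete non-abelian free subgroup.*

There is also a finite application. Babai, Beals and Seress [BBS] proved that a Cayley graph of Sym(n) or Alt(n) has polynomial diameter if a nontrivial generator fixes at least (2/3 + ε)n points. Bamberg, Gill, Hayes, Helfgott, Seress and Spiga [B+] lowered this to 0.37n. For arbitrary generators the best known bound is quasipolynomial [HS]. We remove the threshold.

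**Theorem C.** *For every ε > 0 there is C with the following property. If S generates Sym(n) or Alt(n) and contains a nontrivial element fixing at least εn points, then its Cayley graph has diameter at most $n^C$.*

The proof gives no explicit value of C. We do not address the analogue of Theorem B for the unitary group of the hyperfinite II₁ factor.

**Outline.** We work in ultraproducts of discrete actions. Call a set fixable if some nontrivial element fixes it pointwise. If S is fixable and invariant under c ≠ 1, then S ∪ Fix(c) is fixable (Lemma 2.2). When Fix(c) has maximal measure, we therefore get a contradiction if long Rokhlin towers of c are fixable.

We prove that they are fixable under a hypothesis modelled on Jordan's theorem on permutation groups: some subgroup is ergodic on the complement of its fixed set (§§3–4). Sections 5–6 produce an action satisfying this hypothesis from an extremal counterexample.

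## 2. Preliminaries

Sets are considered modulo null sets. For a group H acting on (X, μ), let $P_H$ be the conditional expectation onto the H-invariant sets. Recall that $P_Hf$ lies in the closed convex hull of Hf in L². We write supp g = X ∖ Fix g.

### Generic elements

For each group H, fix a finitely additive probability measure on all subsets of H that extends the invariant mean on weakly almost periodic functions. An element chosen according to this measure is called **generic**.

In every unitary representation, a generic element averages weakly to the projection onto the invariant vectors. In particular, cosets of infinite-index subgroups have probability zero, and
$$\mathbb E\,\mu(hA\cap A')=\langle P_H1_A,1_{A'}\rangle,\qquad \mathbb E\,\mu(hA\cap A)\ge\mu(A)^2. \tag{2.1}$$

Successive choices mean iterated integrals, with the last choice innermost. Expectations of bounded random functions are taken weakly in L². For successive copies $f_1,\dots,f_r$ of such a function f, we have $\mathbb E\prod f_i=(\mathbb Ef)^r$. Countable additivity is never used for these choices.

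### A class of groups

Let 𝒞 be the class of non-abelian torsion-free groups in which

- commutation is transitive on nontrivial elements, and
- any two non-commuting elements freely generate a free group.

This class contains the non-abelian free groups. It is closed under ultraproducts and non-abelian subgroups.

Let a, b ≠ 1 lie in a group in 𝒞. The centralizer of a is abelian, so it meets every non-abelian subgroup in a subgroup of infinite index. The elements h for which $hah^{-1}$ commutes with b lie in a single coset of this centralizer.

For an action of a countable group M ∈ 𝒞, put
$$Z_M=\bigcup_{g\ne1}\{P_M1_{\operatorname{supp}g}\le 1/4\}.$$
On almost every ergodic component outside $Z_M$, all nontrivial elements have fixed sets of measure at most 3/4. These components are therefore discrete.

**Lemma 2.1.** *There are nontrivial $g_i\in M$ with $\mu(Z_M\cap\operatorname{supp}g_i)\to0$.*

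*Proof.* We use the classical inclusion
$$\operatorname{supp}[a,b]\subset I\cup aI\cup bI,\qquad I=\operatorname{supp}a\cap\operatorname{supp}b$$
(see [ACTT, Proposition 2.1]).

Fix g ≠ 1. Define random elements by $g_0=g$ and $g_{i+1}=[hg_ih^{-1},g_i']$, where $g_i'$ is a new copy of $g_i$ and h is then chosen generically in M. They are nontrivial with probability one. The functions $s_i=\mathbb E P_M1_{\operatorname{supp}g_i}$ satisfy $s_{i+1}\le3s_i^2$. So the assertion holds for the invariant set $\{s_0\le1/4\}$ in place of $Z_M$.

If the assertion holds for two invariant sets, it holds for their union: take nontrivial commutators of conjugates of the corresponding elements. It also passes to increasing countable unions. ∎

Let **t** be the supremum of μ(Fix g), taken over all g ≠ 1 and all discrete ergodic actions of countable groups in 𝒞. Lemma 2.1 gives t ≤ 3/4. Our main task is to prove that t = 0.

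### Ultraproducts

Fix a nonprincipal ultrafilter ω on ℕ. Given actions of countable groups $\Gamma_k$ on standard spaces $X_k$, the group $\mathbb G=\prod_\omega\Gamma_k$ acts on the Loeb space $X=\prod_\omega X_k$. Every measurable set agrees almost everywhere with an ultraproduct of sets. We use three standard facts.

**Saturation.** Consider countably many non-strict inequalities on countably many unknown group elements and sets. Assume that each concerns an ultralimit of uniformly bounded quantities defined at the levels k. Examples of such quantities are measures of Boolean combinations of translates and fixed sets, and the indicator of an equation w = 1. If every finite subsystem can be satisfied with arbitrarily small error, a diagonal argument satisfies the whole system exactly. In particular, the extrema used below are attained.

**Invariant sets.** If $H=\prod_\omega H_k$, then every H-invariant set is an ultraproduct of $H_k$-invariant sets. Indeed, invariance of $A=\prod_\omega A_k$ gives $\sup_{h\in H_k}\mu(hA_k\triangle A_k)\to_\omega0$, and hence $\|1_{A_k}-P_{H_k}1_{A_k}\|_1\to_\omega0$. Thus $P_H$ is computed level by level, and ergodicity passes to ultraproducts.

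**Standard factors.** Given a countable subgroup M and countably many sets, there is a standard M-factor containing those sets in which the elements of M have the same fixed sets. To obtain it, include for each g ∈ M a partition of supp g into three sets, each moved off itself by g. Ergodic components of M are always taken in such a factor.

### Absorption

A **discrete ultraproduct** is an ultraproduct of discrete ergodic actions of countable groups in 𝒞. It is ergodic, its group 𝔾 lies in 𝒞, and μ(Fix g) ≤ t for every g ≠ 1.

Write $\mathbb G_{(S)}$ for the pointwise stabilizer of a set S. Call S **fixable** if $\mathbb G_{(S)}\neq1$. Thus X is not fixable. Call c ≠ 1 **maximal** if it maximizes μ(Fix c) among the nontrivial elements of 𝔾.

**Lemma 2.2.** *In a discrete ultraproduct the following hold.*

*(a) If S is fixable, then $\mathbb G_{(S)}$ is non-abelian.*

*(b) If S is fixable and invariant under c ≠ 1, then S ∪ Fix c is fixable. In particular, if c is maximal, then S ⊂ Fix c.*

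*(c) If a countable non-abelian subgroup M contains a maximal element c, then $Z_M\subset\operatorname{Fix}c$, and $P_M1_{\operatorname{Fix}c}\le t$ outside $Z_M$.*

*Proof.* (a) This follows the idea of [ACTT, Lemma 3.2]. Let g ≠ 1 fix S, and put A = Fix g. Among the elements k not commuting with g, choose one minimizing δ = μ(A ∖ kA).

The non-abelian group $\langle g,kgk^{-1}\rangle$ fixes A ∩ kA. A generic element h of this group does not commute with g. By (2.1), applied to A ∖ kA, we have $\mathbb E\mu(A\setminus hA)\le\delta-\delta^2$. Hence δ = 0, and this group fixes A.

(b) Put C = Fix c. Choose a fixable set S′ of maximal measure with S ⊂ S′ ⊂ S ∪ C. It is c-invariant. Suppose that E = C ∖ S′ is non-null. By (a) and (2.1), some $x\in\mathbb G_{(S')}$ satisfies [c, x] ≠ 1 and μ(E ∩ xE) > 0. But $[c,x]=c\cdot xc^{-1}x^{-1}$ fixes both S′ and C ∩ xC, contradicting maximality.

(c) By Lemma 2.1 and saturation, $Z_M$ is fixable. Now use (b) and the definition of t. ∎

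## 3. Linked sets

In this section a group G acts ergodically on a probability space (B, ν). For R ⊂ B, let $G_R$ be the subgroup fixing B ∖ R pointwise, and put $Q_R=P_{G_R}$.

Call a non-null set d **linked** if, for every g ∈ G, every $G_{d\cup gd}$-invariant function F satisfies
$$F(gv)=F(v)\qquad(v\in d).$$
Translates and finite unions of linked sets are linked. If d is linked and d ∪ gd ⊂ R, then $Q_R1_d=Q_R1_{gd}$.

Throughout this section d is linked and s = ν(d). The next lemma uses a commutator to move part of d out of a set R while leaving the rest of d almost fixed.

**Lemma 3.1.** *Let R ⊃ d and m ∈ G. Put*
$$E=d\cup md,\qquad K=md\setminus R,\qquad \alpha=\|Q_R1_{E\cap R}\|_2^2,\qquad\beta=\alpha+s^{3/2}.$$
*For every $K_0\subset K$ there is σ ∈ G such that*
$$\nu\big(\sigma d\setminus(d\cup K)\big)=O(\beta),\qquad \nu(\sigma d\cap K_0)\ge\tfrac13\nu(K_0)-O(\beta).$$
*The implied constants are absolute.*

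*Proof.* By (2.1), choose $g\in G_R$ with $\nu(g(E\cap R)\cap E\cap R)\le\beta$. The linked set E′ = gE contains K, and ν(E′ ∩ E ∩ R) ≤ β.

Put $q=\lceil s^{-1/2}\rceil$. For successive generic elements $k_1,\dots,k_q$ of G, the quantity
$$\nu\Big(E\cap\bigcup_i k_iE'\Big)+\Big\|\frac1q\sum_i1_{k_iE'}\Big\|_2^2$$
has expectation at most $4qs^2+2s/q+4s^2$. Fix a choice for which it is $O(s^{3/2})$, and put $T=E'\cup\bigcup_ik_iE'$. Then ν(T ∩ E ∩ R) = O(β).

Since E′ is linked,
$$Q_T1_{E'}=Q_T\Big(\frac1q\sum_i1_{k_iE'}\Big).$$
So some $p\in G_T$ satisfies $\nu(pE'\cap E')=O(s^{3/2})$. Since pK ⊂ T, the set
$$N=(T\cap E\cap R)\cup(K\cap p^{-1}E)$$
has measure O(β). Outside N, the element p fixes E ∩ R and moves K out of E.

The functions $Q_E1_d$ and $Q_E1_{md}$ are equal, and their sum is at least $1_E$. Hence some $n\in G_E$ satisfies $\nu(nd\cap K_0)\ge\nu(K_0)/3$.

Put $\sigma=p^{-1}n^{-1}pn$, and let v ∈ d satisfy v, nv ∉ N.

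- If nv ∈ E ∩ R, then p fixes both v and nv, so σv = v.
- If nv ∈ K, then pnv ∉ E, so σv = nv.

Both estimates follow. ∎

**Corollary 3.2.** *Let R be non-null, and suppose that $G_{R\cup d}$ is ergodic on R ∪ d. Then some finite union U of translates of d satisfies*
$$\nu\big(U\triangle(B\setminus R)\big)=O(s^{1/4}),$$
*with a constant depending only on ν(R).*

*Proof.* Apply Lemma 3.1 repeatedly with R ∪ d in place of R. Ergodicity gives α ≤ 4s²/ν(R).

At each step let V be the part of B ∖ (R ∪ d) not yet covered. Choose m with ν(md ∩ V) ≥ sν(V)/2, and take $K_0=md\cap V$. Adding σd reduces ν(V) to at most $(1-s/6)\nu(V)+O(s^{3/2})$. It covers measure $O(s^{3/2})$ in R ∖ d. Stop after $\lceil s^{-5/4}\rceil$ steps. ∎

The second consequence needs no ergodicity assumption on the groups $G_R$.

**Corollary 3.3.** *If s is small enough, there are a finite union D of translates of d and an element n ∈ G with*
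$$\nu(D)\ge1/300,\qquad\nu(D\cap nD)=O(\sqrt s).$$

*Proof.* Put $j=\lfloor1/(20s)\rfloor$ and l = 4j. Greedily choose $m_1,\dots,m_j$ so that $U=\bigcup_am_ad$ has measure at least js/2. Put $E_a=d\cup m_ad$.

*Step 1: choice of R.* Choose successive generic elements $k_1,\dots,k_l$ of G. Put
$$R_i=k_1d\cup\dots\cup k_id,\qquad R=d\cup R_l,$$
with $R_0=\varnothing$. Thus $\nu(R_i)\le1/5$.

Let $d_0$ be the set of v ∈ d such that $k_iv\in R_{i-1}$ for more than l/2 indices i. The functions $v\mapsto1_{R_{i-1}}(k_iv)-\nu(R_{i-1})$ on d are orthogonal in expectation, and their sum exceeds l/4 on $d_0$. Therefore $\mathbb E\nu(d_0)\le16s/l$.

Put $e_a(v)=\sum_i1_{E_a}(k_iv)$. Then
$$\mathbb E\int_de_a^2\le s(2ls+4l^2s^2)\le s,\qquad \mathbb E\,\nu(U\cap R_l)\le\nu(U)/5.$$
By Markov's inequality we can fix the $k_i$ so that
$$\nu(d_0)=O(s^2),\qquad\sum_a\int_de_a^2\le10js,\qquad\nu(U\cap R_l)\le\nu(U)/2.$$

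Let F be $G_R$-invariant with 0 ≤ F ≤ 1. Sum its integrals over the disjoint sets $R_i\setminus R_{i-1}$. Since d is linked, we get $\int_RF\ge\frac l2\int_{d\setminus d_0}F$. Hence
$$\int_dF\le\frac2l\int_RF+O(s^2).\tag{3.1}$$

*Step 2: a set D almost disjoint from R.* Put $F_a=Q_R1_{E_a\cap R}$ and $\alpha_a=\|F_a\|_2^2$. By (3.1), $\int_dF_a^2\le\int_dF_a=O(s^2)$. Using that d is linked,
$$\alpha_a=\int_{E_a\cap R}F_a\le\int_dF_a(1+e_a)\le O(s^2)+O(s)\Big(\int_de_a^2\Big)^{1/2}.$$
By Cauchy–Schwarz, $\sum_a\alpha_a=O(\sqrt s)$.

Apply Lemma 3.1 to each $m_a$, with sets $K_0$ that partition U ∖ R. This gives elements $\sigma_a$. The set $D=\bigcup_a\sigma_ad$ satisfies
$$\nu(D\cap R)=O(\sqrt s),\qquad \nu(D)\ge js/12-O(\sqrt s)\ge1/300.$$

*Step 3: moving D into R.* Let D′ be any translate of D, and put $Z=\{Q_{D'\cup R}1_{D'}>2/3\}$. The set D′ is a union of j translates of the linked set d. So (3.1) gives
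$$\tfrac23\nu(Z)\le\nu(D'\cap Z)\le j\,\nu(d\cap Z)\le\tfrac12\nu(Z)+O(s).$$
Thus ν(Z) = O(s). For generic $h\in G_{D'\cup R}$,
$$\mathbb E\,\nu(hD'\setminus R)=\int_{D'\setminus R}Q_{D'\cup R}1_{D'}\le\tfrac23\nu(D'\setminus R)+O(s).$$
Iterating, we find n with ν(nD ∖ R) = O(s). Together with Step 2, this proves the corollary. ∎

## 4. A theorem of Jordan type

**Proposition 4.1.** *Let a countable group in 𝒞 act ergodically on a standard space. Suppose that a nontrivial subgroup fixes pointwise a set A with 0 < μ(A) < 1, and is ergodic on $A^c$. Then the action is not discrete.*

*Proof.* Suppose that the action is discrete, and pass to its ultrapower. Then A is fixable and $\mathbb G_{(A)}$ is ergodic on $A^c$.

*Step 1: ergodicity of stabilizers.* We have A ∪ gA ≠ X for every g. Otherwise A would be invariant under a nontrivial element fixing gA, and Lemma 2.2(b) would make X fixable.

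So $A^c$ meets each of its translates in positive measure. It follows that, for every set
$$J=A\cap g_1A\cap\dots\cap g_rA,$$
the group $\mathbb G_{(J)}$ is ergodic on $J^c$. Call the sets A ∖ J **exit sets**.

*Step 2: for every g there is n with nA = A and n = g on $A\cap g^{-1}A$.* Among the elements n agreeing with g on this set, minimize δ = μ(A ∖ nA). For $h\in\mathbb G_{(A\cap nA)}$, the element hn is also admissible. By Step 1, a generic such h satisfies $\mathbb E\mu(A\setminus hnA)\le\delta-\delta^2$. Hence δ = 0.

Let G be the group of restrictions to A of the elements preserving A. By Steps 1 and 2, G is ergodic on A, and $G_R$ is ergodic on R for every non-null exit set R. Exit sets are closed under finite unions and under G. So every non-null exit set is linked.

*Step 3: there are non-null exit sets of arbitrarily small measure.* Otherwise, choose g for which μ(A ∖ gA) takes its least positive value. Put J = A ∩ gA and D = A ∖ J.

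By minimality, every $\mathbb G_{(J)}$-translate of D either equals D or is disjoint from D. By Step 1, these translates form a finite partition $D_1,\dots,D_q$ of $J^c$. Each $J\cup D_i$ is a translate of A, so it is fixed by some $c_i\ne1$. After replacing $c_i$ by a power, we may assume that it preserves every part of the partition. Repeated use of Lemma 2.2(b) then makes X fixable, a contradiction.

*Step 4: small sets are fixable.* Let ℬ be the σ-algebra generated by the translates of A. It is atomless by Step 3 and ergodicity.

By Corollary 3.2, the complement in A of a non-null exit set is a limit of exit sets. So is A itself, because G is ergodic. The closure of the family of exit sets is therefore the σ-algebra $\mathcal B|_A$. Consequently, every member of $\mathcal B|_A$ is a limit of sets J as in Step 1.

We claim that every S ∈ ℬ with μ(S) < μ(A) lies in a translate of A. Translate S so that μ(S ∩ A) is maximal, and choose J within ε of S ∩ A. For generic $h\in\mathbb G_{(J)}$,
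$$\mathbb E\,\mu(S\cap hA)\ge\mu(S\cap A)-\varepsilon+\big(\mu(A)-\mu(S)-\varepsilon\big)\,\mu(S\setminus A).$$
Letting ε → 0 shows that S ⊂ A.

*Step 5: Rokhlin towers.* Let c be maximal, and fix an integer q > 2/μ(A). Apply Rokhlin's lemma to the automorphism c of the atomless algebra ℬ, using invariant sets on its periodic part. For every ε > 0 this gives a partition of X into q sets S ∈ ℬ with μ(S) < 2/q and μ(cS △ S) < ε.

All these sets are fixable by Step 4. Since μ(Fix c) ≤ 3/4, one of them satisfies μ(S ∖ Fix c) ≥ 1/(4q). Saturation gives a fixable c-invariant set not contained in Fix c. This contradicts Lemma 2.2(b). ∎

## 5. An extremal action

In this section and the next we assume that **t > 0**.

Choose a discrete ultraproduct containing an element whose fixed set B has measure t. Every nontrivial element of $\mathbb G_{(B)}$ is then maximal and has fixed set B.

We use Thom's theorem on almost laws [Th]: for every j and δ > 0 there is a nontrivial $u\in F_2$ with ‖u(a, b) − 1‖ ≤ δ for all a, b ∈ U(j).

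**Lemma 5.1.** *The group $\mathbb G_{(B)}$ contains a countable non-abelian subgroup L with no nontrivial finite-dimensional unitary representation.*

*Proof.* We choose words $u_j,v_j\in F_2$ recursively and consider the equations
$$a_j=u_j(a_{j+1},b_{j+1}),\qquad b_j=v_j(a_{j+1},b_{j+1})\qquad(j\ge1).$$
The equations with index less than j express all $a_i,b_i$ with i ≤ j as words in $a_j,b_j$, of length at most some $\ell_j$. Take $u_j$ from Thom's theorem for U(j), with $\delta=1/(j\ell_j)$. Let $v_j$ be a conjugate of $u_j$ that does not commute with it.

By Lemma 2.2(a), $\mathbb G_{(B)}$ contains $F_2$. So every finite subsystem has a solution in $\mathbb G_{(B)}$ with $[a_1,b_1]\ne1$. By saturation the whole system has such a solution. Let L be the group it generates. In a finite-dimensional unitary representation of L, each generator lies within 1/j of the identity for all large j. ∎

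Fix such an L and an element c ∈ L ∖ {1}. For any action of L, write $P=P_L$, and write
$$[A]=\{P1_A>0\}$$
for the smallest L-invariant set containing A.

We say that an inclusion of random sets holds **generically** if, for every δ > 0, it holds up to measure δ with probability one.

**Lemma 5.2.** *In any action of L, and for any sets A and A′, a generic x ∈ L generically satisfies $[A\cap xA']\supset[A]\cap[A']$.*

*Proof.* We may pass to a standard factor. By the choice of L, every ergodic component is weakly mixing. Hence the invariant functions on the relatively independent square over the invariant σ-algebra all come from that σ-algebra. Averaging on this square gives
$$\mathbb E\,\|P1_{A\cap xA'}\|_2^2=\|P1_A\cdot P1_{A'}\|_2^2.$$
Also $\mathbb E\,P1_{A\cap xA'}=P1_A\cdot P1_{A'}$. Therefore
$$\mathbb E\,\|P1_{A\cap xA'}-P1_A\cdot P1_{A'}\|_2^2=0,$$
which implies the assertion. ∎

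We now find generators whose common fixed set meets nearly all L-components outside B. The idea is that L-components can be reached at a higher exponential rate than individual points of B.

**Proposition 5.3.** *There are groups $M_k=\langle L,Y_k\rangle\in\mathcal C$, with $Y_k$ finite, and discrete ergodic actions of $M_k$ on standard spaces $(X_k,\mu_k)$, with the following properties. The group L fixes a set $B_k$ pointwise, and*
$$\mu_k(B_k)\to t,\qquad \mu_k\Big(B_k\cup\Big[\bigcap_{y\in Y_k}\operatorname{Fix}y\Big]\Big)\to1.$$

*Proof.* For a finite nonempty set Y of conjugates of c, put
$$F(Y)=\bigcap_{y\in Y}\operatorname{Fix}y,\qquad J(Y)=B\cap F(Y),\qquad W(Y)=[F(Y)]\setminus B.$$
Fix ε ∈ (0, 1). We will find Y with
$$\mu(J(Y))\le\varepsilon,\qquad\mu(B^c\setminus W(Y))\le3\varepsilon.\tag{5.1}$$

*Step 1: constants.* There is η ∈ (0, 1) such that every translate C of B satisfies
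$$\mu\big(\{P1_C>1-\eta\}\setminus B\big)\le\varepsilon t/2.\tag{5.2}$$
Indeed, the set on the left is c-invariant and lies in C up to measure η. If there were no such η, saturation would give a non-null fixable c-invariant subset of $B^c$. This is impossible by Lemma 2.2(b).

Put
$$\tau=t\,\frac{1-2\eta/3}{1-\eta}>t,\qquad\theta=\frac{\varepsilon\eta t}{24}.$$
Choose r so that $\gamma:=\varepsilon\tau^r-2t^r/\theta>0$. Define
$$\Phi(Y)=\mu(W(Y))-2\mu(J(Y))/\theta.$$
By ergodicity, μ(J(Y)) can be made arbitrarily small, so sup Φ ≥ 0. Choose Y with Φ(Y) > max(−1, sup Φ − γ), and abbreviate its three sets to F, J, W. Then μ(J) < θ ≤ ε.

Suppose, for a contradiction, that $\mu(B^c\setminus W)>3\varepsilon$.

*Step 2: a random word.* Put M = ⟨L, Y⟩. Fix y ∈ Y, and put C = Fix y and $\varphi=P_M1_C$. By Lemma 2.2(c), $Z_M\subset J$ and φ ≤ t outside J. Since ∫φ = t, we have $\int(t-\varphi)_+\le\theta$. Hence
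$$\mu\{\varphi<t-\eta t/12\}\le\varepsilon/2,\qquad\int_B\varphi^r\le\mu(J)+t^{r+1}.$$

Consider
$$g=x_0y_1x_1\cdots y_mx_m,$$
with letters chosen from right to left. The $x_i$ are generic in L, and the $y_i$ are uniform in $Y\cup Y^{-1}\cup\{1\}$. If T is the averaging operator of this finite set, then
$$\varphi_m:=\mathbb E\,1_{gC}=(PTP)^m1_C\longrightarrow\varphi\quad\text{in }L^2.$$
Fix m so large that
$$\mu\{\varphi_m<t-\eta t/6\}\le\varepsilon,\qquad\int_B\varphi_m^r\le\mu(J)+t^r.\tag{5.3}$$

For every set A we have $y_ix_iA\supset F\cap x_iA$. Starting from C ⊃ F and applying Lemma 5.2 repeatedly, we obtain
$$[gC]\supset[F]\quad\text{generically}.\tag{5.4}$$

*Step 3: the chance of reaching a new component.* Put
$$\psi=P1_{gC},\qquad\rho=\mathbb E\,1_{[gC]},\qquad\rho'=\mathbb E\,1_{\{\psi>1-\eta\}}.$$
Then $\varphi_m=\mathbb E\psi\le(1-\eta)\rho+\eta\rho'$.

By (5.2), ρ′ ≤ t/2 on $B^c$ outside a set of measure at most ε. Together with (5.3), this shows that ρ ≥ τ on a subset of $B^c\setminus W$ of measure at least ε.

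*Step 4: improving Y.* Take successive copies $g_1,\dots,g_r$ of g, and let $Y'=\{g_iyg_i^{-1}:i\le r\}$. The leftmost letter of $g_i$ is generic in L and is chosen after $g_1,\dots,g_{i-1}$ and after the rest of $g_i$. By Lemma 5.2, generically
$$[F(Y')]\supset\bigcap_i[g_iC].$$
Using (5.4), Step 3 and (5.3), we get
$$\mathbb E\,\mu(W(Y'))\ge\mu(W)+\varepsilon\tau^r,\qquad\mathbb E\,\mu(J(Y'))=\int_B\varphi_m^r\le\mu(J)+t^r.$$
Thus 𝔼Φ(Y′) ≥ Φ(Y) + γ > sup Φ, a contradiction. This proves (5.1).

*Step 5: choosing a component.* Let $\mu_z$ denote the ergodic components of M = ⟨L, Y⟩. Those outside $Z_M\subset J$ are discrete and satisfy $\mu_z(B)\le t$. Consequently
$$\int\Big((t-\mu_z(B))_++\mu_z(B^c\setminus[F])\Big)\,dz\le4\varepsilon.$$
Since $\mu(Z_M)\le\varepsilon$, the integrand is at most 4ε/(1 − ε) on some discrete component. Let ε tend to zero along a sequence. ∎

## 6. Constructing an action of Jordan type

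From now on 𝔾 ↷ X is the ultraproduct of the actions in Proposition 5.3, and $B=\prod_\omega B_k$. This is a discrete ultraproduct with μ(B) = t. The subgroup $\mathbb L=\prod_\omega L$ fixes B pointwise. We regard L as a subgroup of 𝕃. Every nontrivial element of 𝕃, in particular c, is maximal with fixed set B.

Call $y=(y_k)\in\mathbb G$ **good** if
$$\lim_\omega\mu_k\big(B_k\cup[\operatorname{Fix}y_k]\big)=1.$$
Saturation applies to this condition. It is defined at the levels k, and the fixed set of a good element may be null in X. The identity is good, and so are inverses of good elements.

For good elements $y_1,\dots,y_q$, put
$$H(y_1,\dots,y_q)=\prod_\omega\big\langle L,\ y_{1,k}Ly_{1,k}^{-1},\dots,\ y_{q,k}Ly_{q,k}^{-1}\big\rangle.$$
This group fixes $B\cap y_1B\cap\dots\cap y_qB$ pointwise.

**Lemma 6.1.**

*(a) If y and z are good, then $yxzx^{-1}$ is good for some x ∈ 𝕃.*

*(b) Let H be 𝔾 or a group $H(y_1,\dots,y_q)$. Given a good z and sets A, A′, there are h ∈ H and ξ ∈ 𝕃 such that hzξ is good and*
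$$\mu(hA\cap A')\ge\langle P_H1_A,1_{A'}\rangle.$$

*(c) If y is good and Z is H(y)-invariant, then $Z\triangle y^{-1}Z\subset B$.*

*Proof.* We work at level k, allowing errors that tend to zero with k.

(a) We have $\operatorname{Fix}(y\cdot xzx^{-1})\supset\operatorname{Fix}y\cap x\operatorname{Fix}z$. By Lemma 5.2, for generic x ∈ L,
$$[\operatorname{Fix}(yxzx^{-1})]\supset[\operatorname{Fix}y]\cap[\operatorname{Fix}z]\quad\text{generically}.\tag{6.1}$$

(b) Take $h=x_0b_1x_1\cdots b_mx_m$, chosen from right to left, with the $x_i$ generic in L. The blocks $b_i$ are chosen as follows.

- If H = 𝔾, then $b_i$ is uniform in $Y_k\cup Y_k^{-1}\cup\{1\}$.
- Otherwise $b_i=yxy^{-1}$, with y uniform among $y_1,\dots,y_q$ and x generic in L.

The average of h is $(PTP)^m$, where T is the average of one block. As m → ∞, this converges strongly to $P_{H_k}$.

The word hz alternates between generic elements of L and other letters. Let $\Omega_k$ be the intersection of the sets [Fix y] over all possible other letters y, including z. Then $\mu_k(B_k\cup\Omega_k)\to_\omega1$.

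Use (6.1) and the identity $yx(z'\xi)=(yxz'x^{-1})(x\xi)$ inductively. They show that hz = z′ξ′, where ξ′ ∈ L and generically $[\operatorname{Fix}z']\supset\Omega_k$. For large m, some outcome has both required properties up to error 1/k.

(c) Represent Z by sets $Z_k$ invariant under L and $y_kLy_k^{-1}$. Then $Z_k\triangle y_k^{-1}Z_k$ is L-invariant and misses $\operatorname{Fix}y_k$. So it misses $[\operatorname{Fix}y_k]$. ∎

**Lemma 6.2.** *For every good y there is a good n with nB = B and n = y on $B\cap y^{-1}B$.*

*Proof.* Among the good elements n agreeing with y on this set, minimize δ = μ(B ∖ nB). Put H = H(n).

For every H-invariant set Z, Lemma 6.1(c) gives
$$\mu(Z\cap nB)=\mu(Z)-\mu(n^{-1}Z\setminus B)=\mu(Z\cap B).$$
Hence $P_H1_{nB\setminus B}=P_H1_{B\setminus nB}$. This function has squared L²-norm at least δ².

Lemma 6.1(b) therefore gives a good element n′ = hnξ with μ(B ∖ n′B) ≤ δ − δ². Since H fixes B ∩ nB and ξ fixes B, the element n′ agrees with n on $B\cap n^{-1}B$. It is admissible, so δ = 0. ∎

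Let G be the set of restrictions to B of the good elements that preserve B. It is a group by Lemma 6.1(a), because 𝕃 acts trivially on B. We use the notation of §3 for this action, with ν = μ/t.

**Lemma 6.3.** *The group G is ergodic on B. If $y_1,\dots,y_q$ are good and $R=B\setminus\bigcap_iy_iB$, then every $G_R$-invariant subset of B is the intersection of B with an $H(y_1,\dots,y_q)$-invariant set.*

*Proof.* Let $H=H(y_1,\dots,y_q)$, and suppose that A ⊂ B is not such an intersection. Then $\langle P_H1_A,1_{B\setminus A}\rangle>0$. Lemma 6.1(b), with z = 1, gives a good element of H that moves a non-null part of A into B ∖ A. Lemma 6.2 turns it into an element of $G_R$ that does the same.

The same argument with H = 𝔾 proves that G is ergodic. ∎

**Lemma 6.4.** *There are good elements y for which d = B ∖ yB has arbitrarily small positive measure. Every non-null set of this form is linked.*

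*Proof.* By ergodicity and Lemma 6.1(b), some good y satisfies δ = μ(B ∖ yB) > 0.

Apply (2.1) and (6.1) at each level. This gives x ∈ 𝕃 ∖ {1} such that $y'=yxy^{-1}x^{-1}$ is good and
$$\mu(B\setminus y'B)=\mu(B\setminus yxy^{-1}B)\le\delta-\delta^2.$$
The element $yxy^{-1}$ is maximal with fixed set yB. If it preserved B, Lemma 2.2(b) would give B ⊂ yB. So μ(B ∖ y′B) > 0. Iterating proves the first assertion.

Now let n be good with nB = B. Choose x ∈ 𝕃 such that $z=nxyx^{-1}$ is good. Then B ∖ zB = nd.

Let A be $G_{d\cup nd}$-invariant. By Lemma 6.3, A = Z ∩ B for some H(n, y, z)-invariant set Z. The group H(n, y, z) contains both H(y) and $nH(y)n^{-1}$. Thus $\Delta=Z\triangle n^{-1}Z$ is H(y)-invariant.

By Lemma 6.1(c), Δ ⊂ B, so Δ is fixable. It is invariant under the maximal element $ycy^{-1}$, so Δ ⊂ yB. Hence Δ misses d. This means that, for v ∈ d, we have v ∈ A if and only if nv ∈ A. ∎

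**Theorem 6.5.** *We have t = 0. That is, every discrete ergodic action of a countable group in 𝒞 is essentially free.*

*Proof.* Suppose that t > 0, and keep the notation above.

*Step 1: a set disjoint from its translate.* Apply Corollary 3.3 to the sets d = B ∖ yB of Lemma 6.4. We obtain sets $D=\bigcup_i\sigma_id$ with μ(D) ≥ t/300, and good elements n preserving B, with μ(D ∩ nD) arbitrarily small. Here we regard the $\sigma_i$ as elements of 𝔾 preserving B.

For such a D, let M be generated by L and the conjugates of c by the elements $\sigma_iy$. It fixes B ∖ D pointwise. Lemma 2.2(c) gives $Z_M\subset B\setminus D$ and $P_M1_B\le t\le3/4$ on D. So some h ∈ M satisfies μ(hD ∖ B) ≥ μ(D)/5.

By saturation there are D ⊂ B, a good element n, and an element h such that
$$nB=B,\qquad D\cap nD=\varnothing,\qquad h\in\mathbb G_{(B\setminus D)},\qquad\mu(hD\setminus B)>0.$$

*Step 2: a countable subgroup.* Put $K=\mathbb G_{(B\setminus D)}$. It contains H(n). By Lemma 6.1(c), every K-invariant set Z satisfies
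$$n(Z\setminus B)=Z\setminus B.\tag{6.2}$$

Choose a countable group $K_0\le K$ containing L and h, and a standard $\langle K_0,n\rangle$-factor containing B and D, such that $P_{K_0}=P_K$ on the L²-space of this factor. To construct them, enlarge the group and the factor alternately, countably many times. For each f in a countable dense set, add enough elements of K that $P_Kf$ lies in the closed convex hull of $K_0f$.

We now work in this factor, where (6.2) holds for all $K_0$-invariant sets. Put
$$M=\langle K_0,nK_0n^{-1}\rangle,\qquad\Omega=B^c\cup D.$$

*Step 3: ergodicity on Ω.* Let Z ⊂ Ω be $K_0$-invariant. By (6.2),
$$Z\cup nZ=Z\cup n(Z\cap D)=nZ\cup(Z\cap D).$$
The group $K_0$ fixes nD pointwise, and $nK_0n^{-1}$ fixes D pointwise. Hence Z ∪ nZ is M-invariant. Its intersection with Ω is Z.

So the $K_0$-invariant subsets of Ω are exactly the traces of M-invariant sets. Therefore $K_0$ is ergodic on $(\Omega,\mu_z)$ for almost every ergodic component $\mu_z$ of M with $\mu_z(\Omega)>0$.

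*Step 4: the contradiction.* Put V = hD ∖ B. For every M-invariant set Z, the fact that $nhn^{-1}\in M$, together with (6.2), gives
$$\mu(Z\cap nD)=\mu(Z\cap nhD)\ge\mu(Z\cap nV)=\mu(Z\cap V).$$
Thus $\mu_z(B\setminus D)\ge\mu_z(V)$ for almost every z.

Take a typical component with $\mu_z(V)>0$. It is discrete, because $Z_M\subset B$ by Lemma 2.2(c). On this component, $K_0$ fixes B ∖ D pointwise and is ergodic on its complement. Moreover $0<\mu_z(B\setminus D)<1$. This contradicts Proposition 4.1. ∎

## 7. Proofs of the main theorems

### Proof of Theorem A

Let N be the set of points with nontrivial stabilizer. The supremum is clearly at most μ(N).

First suppose that Γ ∈ 𝒞. By Theorem 6.5, almost every component outside $Z_\Gamma$ is essentially free. So $N\subset Z_\Gamma$, and Lemma 2.1 proves the equality. This covers non-abelian free groups.

Now let Γ be MIF. Given finitely many nontrivial $w_i\in\Gamma*\mathbb Z$, some γ ∈ Γ satisfies $w_i(\gamma)\ne1$ for all i [ACTT, Proposition 2.3].

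Given f, f′ ∈ L² and δ > 0, we can even find g satisfying these inequations and
$$\langle gf,f'\rangle\ge\langle P_\Gamma f,f'\rangle-\delta.\tag{7.1}$$
To see this, approximate $P_\Gamma f$ by a convex combination of the vectors sf, with s in a finite set S. Choose γ with $w_i(\gamma s)\ne1$ for all i and all s ∈ S. Then some g = γs satisfies (7.1).

Let a ≠ 1, A = Fix a, and $\varphi=P_\Gamma1_A$. For any set U, two applications of (7.1) give g and g′ with
$$\mu(U\cap gA\cap g'A)\ge\int_U\varphi^2-2\delta.$$
Apply this repeatedly, taking U to be the set not yet covered. After p steps we have $\int_U\varphi^2\le1/p+2\delta$. Since φ > 0 on A, we can cover all but an arbitrarily small part of A. The number of steps depends only on a and the desired error.

Fix ε > 0, and do this for finitely many elements a whose fixed sets nearly cover N. We obtain a fixed list $a_1,\dots,a_r\ne1$, with r ≥ 2, and elements $g_i,g_i'$ such that
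$$\mu\Big(\bigcup_i\big(g_i\operatorname{Fix}a_i\cap g_i'\operatorname{Fix}a_i\big)\Big)\ge\mu(N)-\varepsilon.\tag{7.2}$$
We can also require any given finite set of nontrivial words in $\Gamma*F_{2r}$ to be nontrivial on $(g_i,g_i')$. At each choice, keeping these words reduced in the remaining variables imposes only finitely many nontrivial one-variable inequations.

By saturation, the ultrapower contains elements $g_i,g_i'$ satisfying (7.2) which generate $\Gamma*F_{2r}$ together with Γ. The elements
$$u_i=(g_ia_ig_i^{-1})(g_i'a_ig_i'^{-1})$$
then freely generate a free group, and their fixed sets cover measure at least μ(N) − ε.

By the case already proved, a nontrivial word in the $u_i$ fixes measure at least μ(N) − 2ε. A suitable coordinate of this word is a nontrivial element of Γ fixing measure at least μ(N) − 3ε.

Finally, N is invariant. In a discrete ergodic action μ(N) < 1, so N is null. ∎

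### Proof of Theorem B

Let Γ be a countable discrete MIF subgroup. By Theorem A it acts freely on an invariant set of positive measure. Its orbit relation on that set is a subrelation of a hyperfinite relation, so it is hyperfinite. A group with a free probability-measure-preserving action whose orbit relation is hyperfinite is amenable. ∎

### Proof of Theorem C

We use two known facts about a generating set S of Sym(n) or Alt(n).

1. If S contains a nontrivial element moving at most n/4 points, then the diameter is O(n⁸) [BBS].
2. Fix ℓ and η > 0. For large n there is a random word in S, of length polynomial in n, with the following property. It sends any ℓ-tuple of distinct points to any other with probability within a factor 1 ± η of the uniform probability. The polynomial depends only on ℓ and η [B+, §2].

Suppose that the theorem fails for some ε. Take counterexamples $(n_k,S_k)$ with diameter greater than $n_k^k$, and nontrivial elements $a\in S_k$ fixing at least $\varepsilon n_k$ points. Then $n_k\to\infty$. By fact 1, a moves more than $n_k/4$ points for large k.

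Choose r ≥ 2 with $(1-\varepsilon^2)^r<1/200$. Let $g_1,\dots,g_{2r}$ be independent uniform permutations. Put
$$a_i=g_iag_i^{-1},\qquad u_j=a_{2j-1}a_{2j}.$$
The $u_j$ define an action of $F_r$ on the finite probability space $\operatorname{Sym}(n_k)^{2r}\times\{1,\dots,n_k\}$. Their fixed sets cover measure at least 199/200.

Apply Theorem A to a standard factor of the ultraproduct of these actions. We get a fixed nontrivial $w\in F_r$ such that, for infinitely many k, the expected proportion of points moved by $b=w(u_1,\dots,u_r)$ is less than 1/100.

We must ensure that b ≠ 1. It is a product of some number m of letters $a_i^{\pm1}$, with consecutive indices distinct. Reveal the trajectory of a point one value of the $g_i$ at a time. At each letter, with conditional probability at least 1/4 − o(1), the map $g_i^{-1}$ sends the current point into supp a and the letter ends at a point not seen before.

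Revealing q trajectories in turn shows that b fixes all of 1, …, q with probability at most $(1-4^{-m})^q+o(1)$. Fix q so that this is less than 1/10 for large k.

Consider the events that b moves a given point and that b fixes 1, …, q. Each is a disjoint union of events prescribing at most 2mq values of each $g_i$. By fact 2, we can replace the $g_i$ by independent random words of polynomial length while increasing these probabilities by a factor of at most 2.

After this replacement, b is trivial with probability at most 1/5. By Markov's inequality, it moves more than $n_k/4$ points with probability at most 2/25. So some nontrivial b of polynomial length moves at most $n_k/4$ points.

Fact 1, applied to $S_k\cup\{b\}$, now bounds the diameter for $S_k$ by a polynomial independent of k. This is a contradiction. ∎
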